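# Undecidability of the Spectral Gap in Heisenberg Antiferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Heisenberg antiferromagnet is a graph with a spin 1/2 at each vertex and a positive exchange coupling on each edge. Cubitt, Pérez-García and Wolf proved that the spectral gap problem is undecidable for specially designed interactions, and asked whether this extends to natural models. We prove that it does, for Heisenberg antiferromagnets with integer couplings on two-dimensional periodic graphs of degree at most 8. One can either fix the graph or bound the couplings by an absolute constant. The result holds with free boundaries, with periodic boundaries, and for the bulk gap. In every finite volume, the ground state of our models is unique and is an explicit product of two-spin and four-spin singlets, whether or not there is a gap. The proof embeds exact cover problems in the antiferromagnet without perturbation theory. It then uses the irrational ground energy of one small cluster to create excitations of arbitrarily small energy exactly when a Turing machine halts.

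## 1 Introduction

The Heisenberg antiferromagnet on a graph is the Hamiltonian
$$H=\sum_{uv}J_{uv}\,S_u\cdot S_v,\qquad J_{uv}>0,$$
where $S_v$ is the spin-1/2 operator at vertex $v$ and the sum runs over the edges. It is a basic model of quantum magnetism. Its interaction is two-body, rotation invariant, symmetric in the two spins, and the same on every edge up to a positive factor. A central question about a periodic graph is whether the gap above the ground state survives in the thermodynamic limit. For the kagome lattice this is still open (see [17]).

For general interactions, no algorithm answers this question [7]. The authors of [7] describe their models as "highly artificial" and leave open whether the result extends to more natural ones. The problem is raised again in [5]. This paper addresses the following questions:

- Does undecidability persist when the only interaction is antiferromagnetic exchange between spins 1/2?
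- Does it depend on the boundary conditions?
- Does it persist when the ground state is known explicitly?

### 1.1 Motivating examples

Three lines of earlier work are relevant.

The first is the construction of undecidable models. The original one is a nearest-neighbour model on the square lattice [7]. It was extended to chains [1], to phase diagrams [2], and to four-body interactions invariant under lattice rotations [5]. More recently, Xu et al. [17] proved undecidability of the bulk gap, which involves no boundary condition. All these constructions encode a quantum computation in a history state, using spins of very large dimension and interactions designed for that purpose.

The second is the complexity of the Heisenberg model on finite graphs. Its ground energy is QMA-hard to estimate [14] and NP-hard to approximate [13], and the model can simulate any other spin system [6]. These simulations are approximate, with couplings that grow with the size of the system and the required precision. They do not apply to our problem, where one set of couplings must serve for all sizes and resolve arbitrarily small energies.

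The third is a family of solvable frustrated magnets. In the diamond chain [16] and the diamond lattices of Morita and Shibata [12], each bond of a lattice is replaced by a pair of spins whose total spin is conserved. For suitable couplings, the ground states correspond exactly to the perfect matchings of the lattice. This is the closest precedent for our gadgets: the *links* of Section 3 are these diamond units.

### 1.2 Our contributions

Our main result maps a Turing machine $M$ and an integer $n$ to a periodic antiferromagnet that is gapless if $M$ halts on $n$, and has gap at least 1 otherwise. To our knowledge, this is the first undecidability result for the gap of a model with only Heisenberg interactions. In detail:

1. We extend the correspondence of [16, 12] from perfect matchings to weighted exact covers, with a lower bound on the energy of every imperfect cover (Proposition 6).
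2. We deduce that antiferromagnets exactly simulate a class of weighted two-dimensional local rules (Theorem 9).
3. We design a rule whose finite configurations have arbitrarily small positive weight exactly when $M$ halts on $n$ (Lemmas 11 and 12), and which cannot gain from violating its constraints (Lemma 10).
4. We obtain undecidability for free and periodic boundaries (Theorem 13), both on a fixed graph and with bounded couplings (Corollary 14).
5. We obtain the same for the bulk gap of [17] (Theorem 15).

Several ideas are borrowed. Drawing a computation with tiles is classical [3, 15], and multiplying numbers by tiles with carries is due to Kari [10]. Adding many small excitations to fill the half-line, above a ground state shared with a gapped model, appears in the uncle Hamiltonians of [8]. The star Hamiltonians of Lemma 4 are, with one exception, special cases of the Lieb–Mattis model [11].

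## 2 Periodic antiferromagnets and spectral gaps

We write $e_1,e_2$ for the unit vectors of $\mathbb Z^2$ and measure distances in the $\ell^\infty$ norm. We write $[P]$ for 1 if $P$ holds and 0 otherwise.

**Definition 1.** A *periodic antiferromagnet* is a graph on $\mathbb Z^2\times V_0$, with $V_0$ finite, together with positive integer couplings on its edges, all invariant under translations. The set $\{z\}\times V_0$ is the *cell* $z$. Every edge lies within a cell or joins cells $z$ and $z+e_i$.

For $L\ge2$, we denote by $H_L$ the Heisenberg Hamiltonian of either the subgraph induced by the cells of the *box* $\{1,\dots,L\}^2$, or the quotient graph on the *torus* $(\mathbb Z/L\mathbb Z)^2$. Statements about $H_L$ refer to both.

**Definition 2.** The antiferromagnet is *gapped with gap $\gamma$* if, for all $L\ge 2$, the lowest eigenvalue $E_{\min}(L)$ of $H_L$ is simple and all other eigenvalues exceed it by at least $\gamma$. It is *gapless* if, for every $E\geq 0$, the distance from $E_{\min}(L)+E$ to the spectrum of $H_L$ tends to 0 as $L\to\infty$.

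These properties imply the corresponding ones in [7]. We study the following problem.

**Problem (GAP).**
- **Input:** a periodic antiferromagnet, promised to be either gapless or gapped with gap 1.
- **Question:** is it gapless?

The following constants are fixed throughout:
$$\eta=10^{-3},\qquad \varepsilon=10^{-6},\qquad \xi=2\sqrt2\cdot10^6-2828427=0.1247\ldots,\qquad\lambda=\xi^2.$$

## 3 Gadgets and exact covers

In this section we attach a pair of spins to each set of an exact cover problem. The pair is a triplet when the set is used. Otherwise it is a singlet, and is then invisible to the rest of the system.

### 3.1 Block systems

**Definition 3.** A *block system* consists of *monomers* and *blocks*. A block $c$ is a set of 2 to 7 monomers with a *price* $w_c$, where $|w_c|\le3\varepsilon$. Some blocks of size 2 are called *links*. Some blocks of size 3 are called *special*; they have price $-\varepsilon\xi$ and one distinguished monomer. We require that:

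- each monomer lies in at most three blocks;
- two blocks that meet share exactly one monomer, and at least one of them is a link.

A *finite part* of the system is a finite set of blocks together with a finite set $R$ of monomers. One of its blocks is *cut* if it is not contained in $R$.

We place one spin $S_r$ on each monomer $r\in R$, and two spins on each block $c$. These two spins form the *dimer* of $c$, with total spin $T_c$. The operator $N_c=T_c^2/2$ is 0 on the singlet and 1 on the triplet. Up to the constant $3/4$, it is the Heisenberg interaction within the dimer. Define
$$K_c=2\sum_{r\in c\cap R}j_{cr}\,T_c\cdot S_r,$$
where $j_{cr}=2$ if $r$ is the distinguished monomer of a special block $c$, and $j_{cr}=1$ otherwise. Put $E_c=4+2\sqrt2$ for special blocks and $E_c=|c|+2$ for the others. The Hamiltonian of the finite part is
$$\widetilde H=\sum_c\,(a_cN_c+K_c)+\eta|R|,\qquad a_c=E_c-\eta|c|+w_c. \tag{1}$$

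Up to a constant, this is a Heisenberg antiferromagnet of degree at most 8, with couplings in $(0,10)$. For a special block the irrational terms cancel, and $a_c=6.825427$.

The operators $N_c$ commute with each other and with $\widetilde H$. The *sector* of a set $A$ of blocks is the subspace where $N_c=[c\in A]$ for all $c$. The blocks of $A$ are *active*. Since $T_c$ vanishes on the singlet, inactive blocks contribute nothing to (1).

### 3.2 Stars

The *star* of an active block consists of its monomers and its dimer, which is a spin 1. On it we define $G_c=K_c+E_c$.

**Lemma 4.** Let $c$ be an active uncut block.

1. We have $0\le G_c\le16$. The kernel of $G_c$ is nonzero and has total spin $|c|/2-1$.
2. If $c$ is a link, the kernel is spanned by one singlet, and the next eigenvalue of $G_c$ is 2.
3. If the terms of one or more monomers are deleted from $G_c$, the remaining operator is at least $1/2$.

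*Proof.* Suppose $c$ is not special, and let $k=|c|$. Then $K_c=2T_c\cdot S$, where $S$ is the total spin of the monomers. If $S$ has spin $s$ and the star has spin $j$, the eigenvalue is $j(j+1)-2-s(s+1)$. Its minimum over $j$ is $-2s-2$ for $s\ge1$, it is $-2$ for $s=1/2$, and it is 0 for $s=0$. So the lowest eigenvalue is $-(k+2)$, reached exactly for $s=k/2$ and $j=k/2-1$. For $k=2$ the eigenvalues are $-4,-2,0,2$, and the first is simple. With fewer than $k$ monomers, the lowest eigenvalue is at least $-(k+1)$.

Suppose $c$ is special. Write $K_c=2T_c\cdot S+4T_c\cdot S_3$, where $S$ is the total spin of the two undistinguished monomers. The second term has eigenvalues $-4$ and 2. If $S$ has spin 0, then $K_c\ge-4$. If $S$ has spin 1, let $x\in\{0,1,2\}$ be the spin of $T_c+S$, so that the first term equals $x(x+1)-4$. When the star has spin at least $3/2$, we have $x\geq1$ and $K_c\ge-6$.

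Spin $1/2$ occurs twice, with $x=0$ and $x=1$. On this two-dimensional multiplicity space, $4T_c\cdot S_3$ has eigenvalues $-4$ and 2. Its diagonal entry at $x=0$ vanishes, because $T_c$ has zero expectation in a singlet. Its other diagonal entry is therefore $-2$, and its off-diagonal entries have modulus $2\sqrt2$. Hence $K_c$ has diagonal $(-4,-4)$ and eigenvalues $-4\pm2\sqrt2$. After deleting a monomer, the remaining $j_{cr}$ sum to at most 3, so the remaining terms are at least $-6\ge -E_c+1/2$.

Finally, $2T_c\cdot S_r\le1$ gives $G_c\le7+9$ in all cases. ∎

**Lemma 5.** If two active uncut blocks $c$ and $c'$ meet, then $G_c+G_{c'}\ge1/33$.

*Proof.* We may assume that $c$ is a link. Let $r$ be the shared monomer, and let $P$ project onto the kernel of $G_c$. Lemma 4 gives $G_c\ge2(1-P)$. The kernel is a singlet, so $PS_rP=0$, and Lemma 4(3) gives $PG_{c'}P\ge P/2$. For a unit vector $\psi$,
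$$\tfrac12\|P\psi\|^2\le\|G_{c'}^{1/2}P\psi\|^2\le2\langle\psi,G_{c'}\psi\rangle+32\|(1-P)\psi\|^2.$$
Therefore $1\le4\langle\psi,G_{c'}\psi\rangle+65\|(1-P)\psi\|^2\le33\langle\psi,(G_c+G_{c'})\psi\rangle$. ∎

### 3.3 The energy of a sector

For a set $A$ of uncut blocks, let $\mu_r$ be the number of its blocks that contain $r$. Define
$$w(A)=\sum_{c\in A}w_c,\qquad \delta(A)=\sum_{r\in R}|\mu_r-1|.$$
We call $A$ an *exact cover* if $\delta(A)=0$.

**Proposition 6.** Let $A$ be a set of blocks, and let $A^\circ$ be the set of its uncut blocks. In the sector of $A$,
$$\widetilde H\ge w(A^\circ)+\eta\,\delta(A^\circ)+\tfrac14|A\setminus A^\circ|.$$
If $A$ is an exact cover, then $\widetilde H=w(A)+\sum_{c\in A}G_c$ in this sector, and its lowest eigenvalue there is $w(A)$.

*Proof.* By Lemma 4(3), a cut active block contributes at least $1/2-7\eta-3\varepsilon\geq 1/4$. Compute the $\mu_r$ from $A^\circ$. Since $\sum_{c\in A^\circ}|c|=\sum_r\mu_r$, the rest of (1) equals
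$$w(A^\circ)+\sum_{c\in A^\circ}G_c+\eta\sum_r(1-\mu_r).$$
A block meets at most 14 others, and $A^\circ$ contains exactly $\sum_r\binom{\mu_r}2$ pairs of blocks that meet. Summing Lemma 5 over these pairs gives
$$\sum_{c\in A^\circ}G_c\ge\frac1{14\cdot33}\sum_r\binom{\mu_r}{2}\ge2\eta\sum_r\max(\mu_r-1,0),$$
which proves the inequality. In an exact cover the stars are disjoint, so all the $G_c$ can vanish together. ∎

## 4 Simulation of priced rules

We now pass from exact covers to local rules on $\mathbb Z^2$. The simulation must reproduce the price of each valid configuration exactly, and it must also control the invalid ones.

### 4.1 Priced rules

Let $\Sigma$ be a finite alphabet with a blank symbol $\#$. A *pattern* is a $3\times3$ array over $\Sigma$. A *configuration* is a map $\sigma:\mathbb Z^2\to\Sigma$, and $\sigma[z]$ is its pattern centred at $z$. It is *finite* if it is blank at all but finitely many sites, and *$L$-periodic* if it is invariant under $L\mathbb Z^2$.

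**Definition 7.** A *priced rule* consists of a set of *allowed* patterns, containing the blank pattern, and a price
$$p(t)=p_0(t)-\varepsilon\xi f(t)$$
for every pattern $t$. Here $p_0(t)$ is rational, $f(t)\in\{0,1\}$, both vanish on the blank pattern, and $|p_0(t)|,|p(t)|\le3\varepsilon$.

A site $z$ is a *defect* of $\sigma$ if $\sigma[z]$ is not allowed. We write $\operatorname{def}(\sigma)$ for the number of defects and $p(\sigma)=\sum_zp(\sigma[z])$. For an $L$-periodic configuration, both are computed over one period. The rule is *stable* if every finite configuration satisfies
$$p(\sigma)\ge-9\varepsilon\operatorname{def}(\sigma). \tag{2}$$

**Remark.** For a stable rule, (2) also holds for periodic configurations. Apply it to a piece made of $k\times k$ periods, surrounded by blanks. The border changes both sides by $O(k)$, so it suffices to divide by $k^2$ and let $k\to\infty$.

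### 4.2 Balance constraints

A *balance constraint* is a pair $(U,V)$ of sets of Boolean variables, possibly overlapping and not both empty. It requires $y(U)=y(V)\le1$, where $y$ counts the variables equal to 1.

We represent each variable by a block, which is active when the variable equals 1. For a constraint with $|U|=k$ and $|V|=\ell$, we create a *path* of new monomers $r_1,\dots,r_{2k+2\ell}$, with a link $\{r_i,r_{i+1}\}$ of price 0 for each $i<2k+2\ell$. We add $r_{2i-1}$ to the block of the $i$-th variable of $U$, and $r_{2k+2j}$ to the block of the $j$-th variable of $V$.

**Lemma 8.** For any set of active blocks, let $\delta'$ be the sum of $|\mu_r-1|$ over the path. Then
$$|y(U)-y(V)|\le\delta',\qquad y(U)\le1+\delta'.$$
Conversely, if the variables satisfy the constraint, exactly one choice of links gives $\delta'=0$.

*Proof.* Consider the sum $\sum_i(-1)^{i+1}(\mu_{r_i}-1)$. A link with both ends in the range of summation contributes 0. Over the whole path, the sum is $y(U)-y(V)$. If $k\geq 1$, the sum over $i\le2k-1$ is at least $y(U)-1$. This proves both inequalities.

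If the constraint holds, the variables cover either no monomer of the path, or one monomer of odd index and a later one of even index. The remaining monomers form paths of even order, each of which has a unique perfect matching. ∎

### 4.3 The simulation

Fix a priced rule, and call its non-blank allowed patterns *tiles*. For $e\in\{e_1,e_2\}$, let $t^{+e}$ and $t^{-e}$ be the six-site parts of a pattern $t$ that it shares with the patterns centred at $+e$ and at $-e$. Thus $\sigma[z]^{+e}=\sigma[z+e]^{-e}$ for every configuration.

The cell $z$ contains one variable $(z,t)$ of price $p_0(t)$ for each tile $t$, and one variable $(z,*)$ whose block is special. It also contains the paths and links of the following constraints, omitting those where both sets are empty.

- **(C1)** $U=V=\{(z,t):t\text{ is a tile}\}$.
- **(C2)** For each $e\in\{e_1,e_2\}$ and each non-blank six-site part $g$: $U=\{(z,t):t^{+e}=g\}$ and $V=\{(z+e,t):t^{-e}=g\}$.
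- **(C3)** $U=\{(z,t):f(t)=1\}$ and $V=\{(z,*)\}$.
- **(C4)** $U=V=\{(z,*)\}$.

This is a block system. The block of $(z,*)$ has three monomers, one of which we distinguish, and the block of $(z,t)$ has between three and seven. Blocks of different variables are disjoint. Two monomers of one variable are never consecutive on a path. The monomers of a block of cell $z$ lie in the cells $z$, $z-e_1$ and $z-e_2$.

Let $\widetilde H_L$ be the Hamiltonian (1) of the blocks and monomers in the box or the torus. Cut blocks occur only in the box, where we regard the variables outside as equal to 0.

By Lemma 8 there is exactly one exact cover in which every variable is 0. We call it the *vacuum*. Let $\Omega_L$ be the state in which each link of the vacuum is in its four-spin singlet and every other dimer is in its singlet. It is a product over the cells.

**Theorem 9.** For a stable priced rule and $L\ge2$, the following hold.

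1. In the sector of any set $A$, we have $\widetilde H_L\ge\frac\eta2\delta(A^\circ)+\frac14|A\setminus A^\circ|$.
2. In the vacuum sector, $\widetilde H_L\Omega_L=0$ and all other eigenvalues are at least 2.
3. In the sector of any other exact cover, the lowest eigenvalue is $p(\sigma)$ for some non-blank configuration $\sigma$ without defects. This $\sigma$ is finite for the box and $L$-periodic for the torus.
4. If $\sigma$ has no defects and is blank outside $\{2,\dots,L-1\}^2$, then $p(\sigma)$ is an eigenvalue of $\widetilde H_L$. An eigenvector agrees with $\Omega_L$ in all cells at distance more than 2 from the non-blank sites.

*Proof.* Let $A$ be a set of uncut blocks and $\delta=\delta(A)$. For item 1, by Proposition 6 and since $367\varepsilon\le\eta/2$, it suffices to prove
$$w(A)\ge-367\,\varepsilon\delta. \tag{3}$$
On the torus we lift everything to the plane and count over one period.

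Call a cell *crowded* if at least two of its tile variables are active. By Lemma 8 applied to (C1), the number of crowded cells is at most the part of $\delta$ that comes from the paths (C1). These cells contain at most $2\delta$ active tile variables in total. Let $t_z$ be the active tile of cell $z$ if there is exactly one, and the blank pattern otherwise, including outside the box. Let $\sigma(z)$ be the central symbol of $t_z$.

An edge $\{z,z+e\}$ of $\mathbb Z^2$ is a *mismatch* if $t_z^{+e}\ne t_{z+e}^{-e}$. There is no mismatch when $z$ lies outside the box, because $A$ has no cut block. A mismatch with no crowded endpoint violates a constraint (C2) attached to that edge. So there are at most $4\delta$ mismatches.

If the $3\times3$ square centred at $z$ contains no mismatch, then $\sigma[z]=t_z$. Each edge lies in six such squares. Hence $\sigma[z]\ne t_z$ for at most $24\delta$ sites, and in particular $\operatorname{def}(\sigma)\le24\delta$. Using (C3), then the bound on crowded cells, then the last estimate, we get
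$$w(A)\ \ge\sum_{(z,t)\in A}p(t)-\varepsilon\delta\ \ge\ \sum_zp(t_z)-7\varepsilon\delta\ \ge\ p(\sigma)-151\varepsilon\delta.$$
Stability gives $p(\sigma)\ge-216\varepsilon\delta$, which proves (3).

Item 2 follows from Proposition 6 and Lemma 4(2).

If $\delta=0$, all constraints hold, so $\sigma[z]=t_z$ for every $z$ and $w(A)=p(\sigma)$. If moreover $\sigma$ is blank, then all variables are 0 and $A$ is the vacuum. This proves item 3.

For item 4, activate $(z,\sigma[z])$ whenever $\sigma[z]$ is non-blank, and $(z,*)$ whenever $f(\sigma[z])=1$. None of these blocks is cut, and all constraints hold. Lemma 8 completes them to an exact cover of price $p(\sigma)$, and Proposition 6 applies. ∎

## 5 A rule with small positive prices

Fix a deterministic Turing machine $M$ whose tape has cells $1,2,\dots$ and whose head never moves left of cell 1. Its input $m\ge0$ is written in unary, and it stays motionless once it has halted. Fix also $n\ge0$.

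In the rule below, the valid finite objects are squares. A square guesses an input $m$, draws a halting computation on $m$, and pays a multiple of $(m-n)^2$. It also pays a positive amount that can be made arbitrarily small.

### 5.1 The rule

A site is *occupied* if its symbol is not $\#$. An occupied site is a *floor*, *ceiling*, *left* or *right* site if its neighbour on that side is unoccupied. A *SW corner* is both a floor site and a left site, and a *NE corner* is defined likewise. The *depth* $d(z)$ of an occupied site is the number of consecutive occupied sites directly below it.

We need two finite sets of numbers. The *tokens* are $1$ and $-\xi$. Put $Q=2828427$ and $P=8\cdot10^{12}-Q^2>0$. Since $(\xi+Q)^2=8\cdot10^{12}$,
$$\lambda\cdot1=P-2Q\xi,\qquad\lambda\cdot(-\xi)=2PQ-(P+4Q^2)\xi. \tag{4}$$
Let $B$ be the largest of $P$, $2Q$, $2PQ$ and $P+4Q^2$. The *carries* are the numbers $u-v\xi\in[-1,1]$ with integers $0\le u,v\le B$.

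A non-blank symbol consists of the fields named below. A pattern is allowed if its centre satisfies all the following conditions. A condition on a pair of sites or on a window is imposed at each of its sites.

- **(R1) Shape.** In each $2\times2$ window, the occupied sites form a rectangle, possibly empty.

- **(R2) Diagonal.** An occupied site has a type $+$, $0$ or $-$.
  - Adjacent occupied sites, read from left to right or from top to bottom, have types $(+,+)$, $(+,0)$, $(0,-)$ or $(-,-)$.
  - Floor sites and right sites are not of type $+$. Ceiling sites and left sites are not of type $-$.
  - A site $z$ of type 0 is a SW corner, or else $z-e_1-e_2$ has type 0. It is a NE corner, or else $z+e_1+e_2$ has type 0.

- **(R3) Aperiodicity.** An occupied site carries a Wang tile, and adjacent tiles match. We use a fixed tile set that tiles the plane but has no periodic tiling, which exists by Berger's theorem [3, 15].

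- **(R4) Input.** An occupied site $z$ has a bit $b(z)$. Vertically adjacent bits are equal, and horizontally adjacent bits do not increase from left to right.

- **(R5) Computation.** An occupied site carries a tape symbol, and possibly the head with its state.
  - A floor site carries the input symbol if $b=1$ and the empty tape symbol otherwise. It carries the head, in the initial state, exactly when it is a SW corner.
  - At any other occupied site, this field is obtained by one step of $M$ from the three sites below, which carry at most one head.
  - No head is about to move to an unoccupied site, and a head on a ceiling site has halted.

- **(R6) Contraction.** An occupied site $z$ has a mark bit, a value $\beta(z)\in\{0,1,-\xi\}$ and a carry $\kappa(z)$. We set $\beta=\kappa=0$ on unoccupied sites. SW corners are marked, and right sites have $\kappa=0$. Put $s(z)=1$ if $z$ is marked and $z+e_2$ is not, and $s(z)=0$ otherwise. Every occupied site satisfies
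$$\beta(z)+\kappa(z)=\lambda\beta(z+e_2)+\kappa(z-e_1)+s(z). \tag{5}$$

An unoccupied site has price 0. An occupied site $z$ has price
$$\varepsilon\,\beta(z)\,[z\text{ floor}]+\frac{\varepsilon\,q(z)}{(2n+1)^3},$$
where
$$q(z)=b(z)\bigl(2[z\text{ of type }-]+[z\text{ of type }0]-2n[z\text{ floor}]\bigr)+n^2[z\text{ SW corner}].$$

We set $f=1$ exactly on floor sites with $\beta=-\xi$. Since $|q|\le2(2n+1)^3$, this is a priced rule. Its allowed patterns and the map $f$ are computable from $M$ and do not depend on $n$.

### 5.2 Stability

We use the following consequence of (R1) twice.

$(\ast)$ *If $z$ and $z+e_1$ are occupied and have different depths, the smaller being $k$, then $z-ke_2$ and $z+e_1-ke_2$ are defects.*

Indeed, these two sites and the two below them form a window with exactly three occupied sites.

**Lemma 10.** The rule is stable.

*Proof.* Let $\sigma$ be finite and $D=\operatorname{def}(\sigma)$. It suffices to prove
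$$\sum_{z\text{ floor}}\beta(z)\ge-8D\qquad\text{and}\qquad\sum_zq(z)\ge-(2n+1)^3D.$$

*First inequality.* Put $\varphi(z)=\lambda^{d(z)}$ on occupied sites and $\varphi(z)=0$ elsewhere. Multiply (5) by $\varphi(z)$ and sum over $z$. The terms in $\beta$ telescope along each vertical run of occupied sites. At a defect, the two sides of (5) differ by at most 5. Hence
$$\sum_{z\text{ floor}}\beta(z)\ \ge\ \sum_z\kappa(z)\bigl(\varphi(z+e_1)-\varphi(z)\bigr)-5D.$$
A right site contributes to the last sum only if it is a defect, and then at most 1 in absolute value. Any other nonzero term comes from two occupied sites of different depths. It has absolute value at most $\lambda^k$, with $k$ as in $(\ast)$, and we charge it to the defect $z-ke_2$. Each defect is charged at most $\sum_{k\ge0}\lambda^k\le2$. This gives the bound $-8D$.

*Second inequality.* For a floor site $z$ with $b(z)=1$, let $v(z)$ be the sum of $q$ over the vertical run starting at $z$, without the corner terms. Then $v(z)\ge-2n$, and the other runs contribute nonnegatively. At most $(2n+1)^2D$ such sites lie within distance $n$ of a defect, and together they contribute at least $-(2n+1)^3D$.

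Consider any other such site $z$ with $v(z)<0$. By (R2) and (R4), going up from $z$ we meet occupied sites with $b=1$ and type $-$, until we reach type 0 or have passed $n$ sites. If the first $n$ sites all had type $-$, we would have $v(z)\ge0$. So $z+(j-1)e_2$ has type 0 for some $1\le j\le n$, and
$$v(z)\ge2j-1-2n.$$

Follow the diagonal from this site towards the south-west. By (R2) and $(\ast)$, each step from a site of positive depth leads to a site of type 0 whose depth is smaller by one. So $z-(j-1)e_1$ is a floor site of type 0. By (R1) its south-west neighbour is unoccupied, so by (R2) it is a SW corner.

We charge $z$ to this corner. A corner is charged at most once for each $j$, so its total charge is at least $\sum_{j=1}^n(2j-1-2n)=-n^2$. Its own term $n^2$ compensates for this. ∎

### 5.3 Configurations without defects

**Lemma 11.** Let $\sigma$ be a non-blank configuration without defects, finite or periodic. Then $p(\sigma)>0$. If $M$ does not halt on $n$, then $p(\sigma)\ge\varepsilon/(2n+1)^3$.

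*Proof.* By (R1), horizontally adjacent occupied sites have vertical runs with the same ends, and symmetrically. So each connected component of occupied sites is a product $I\times J$ of intervals, and distinct components are not diagonally adjacent. As $\sigma$ is finite or periodic, each of $I$ and $J$ is finite or equal to $\mathbb Z$. By (R3), they are not both $\mathbb Z$.

By (R2), every finite row or column of the component contains a site of type 0. The diagonal through such a site cannot continue forever in either direction, so it ends at a SW corner and at a NE corner. The component is therefore a square, with type 0 on its diagonal, $-$ below it and $+$ above it.

By (R4), $b=1$ exactly on the first $m$ columns, for some $m\ge0$. By (R5), the rows are successive configurations of $M$ on input $m$, and $M$ halts on $m$. The sum of $q$ over the square is
$$n^2+\sum_{j=1}^m(2j-1-2n)=(m-n)^2.$$
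Summing (5) along a row cancels the carries. By induction from the top row, the sum of $\beta$ over the floor is $\sum_zs(z)\lambda^{d(z)}$. The square thus has price
$$\frac{\varepsilon(m-n)^2}{(2n+1)^3}+\varepsilon\sum_zs(z)\lambda^{d(z)}. \tag{6}$$
The last sum is positive, because the SW corner is marked. If $M$ does not halt on $n$, then $m\ne n$. Finally, $p(\sigma)$ is a non-empty sum of terms of the form (6). ∎

**Lemma 12.** If $M$ halts on $n$, then for every $h\ge0$ there is a finite configuration without defects of price $\varepsilon\lambda^h$.

*Proof.* Take one square with $m=n$. If its side is large enough, we can fill in the fields of (R2)–(R5). Take the side also at least $h+1$ and $(2B)^h$, and mark the lowest $h+1$ sites of the left column. By (6), it remains only to choose $\beta$ and $\kappa$ satisfying (R6).

First, any carry $u-v\xi$ is a sum of at most $2B$ tokens, ordered so that all successive remainders are carries. If the number is positive, then $u\ge1$ and we subtract the token 1. If it is negative, then $v\ge1$ and we subtract the token $-\xi$. In both cases the result stays in $[-1,1]$, and $u+v$ decreases by one. By (4), this applies to $\lambda$ times any token.

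Number the rows from the bottom. In rows $h+1$ and above, set $\beta=\kappa=0$, except for $\beta=1$ at the first site of row $h+1$. This token *owns* the first $(2B)^h$ columns.

Suppose that each token of row $i+1$, where $1\le i\le h$, owns an interval of $(2B)^i$ columns starting at its own column, and that these intervals are disjoint. For each token, split its interval into $2B$ equal parts, and write $\lambda$ times the token as a sum of tokens as above. In row $i$, place these tokens in order at the starts of the parts, which they then own. Put $\beta=0$ elsewhere in the row. Along the interval, let $\kappa$ be the remainder not yet placed, and let $\kappa=0$ outside the intervals. Then (5) holds in row $i$, and $\kappa=0$ at the end of each interval. We conclude by downward induction on $i$. ∎

## 6 Undecidability

### 6.1 Boxes and tori

**Theorem 13.** From a Turing machine $M$ one can compute a periodic graph of degree at most 8 and, for each $n\ge0$, positive integer couplings on it of size at most $10^7(2n+1)^3$, such that:

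1. for every $L\geq 2$, the unique ground state of $H_L$ is $\Omega_L$, a product of two-spin and four-spin singlets that does not depend on $n$;
2. if $M$ does not halt on $n$, the antiferromagnet is gapped with gap 1;
3. if $M$ halts on $n$, it is gapless.

*Proof.* Apply the construction of Section 4.3 to the rule of Section 5, which is stable by Lemma 10. The graph depends only on $M$. The couplings of (1) lie in $(0,10)$ and are integer multiples of $1/W$, where $W=10^6(2n+1)^3$. Multiplying them by $W$ gives a periodic antiferromagnet, for which $H_L$ equals $W\widetilde H_L$ plus a constant.

We list the sectors of $W\widetilde H_L$ using Theorem 9.

- In the vacuum sector, $\Omega_L$ has energy 0 and the other eigenvalues are at least $2W$.
- In a sector that is not an exact cover, the energy is at least $W\eta/2\ge1$.
- In the sector of any other exact cover, the energy is positive by Lemma 11. If $M$ does not halt on $n$, it is at least $W\varepsilon/(2n+1)^3=1$.

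This proves items 1 and 2.

Suppose that $M$ halts on $n$, and fix $E\ge0$ and $h\ge0$. Put $\theta=W\varepsilon\lambda^h$. For all large $L$, we can place $\lfloor E/\theta\rfloor$ copies of the square of Lemma 12 in $\{2,\dots,L-1\}^2$, separated by blank sites. By Theorem 9(4), $W\widetilde H_L$ then has an eigenvalue within $\theta$ of $E$. Since $\theta\to0$ as $h\to\infty$, item 3 follows. ∎

**Corollary 14.** GAP is undecidable under each of the following restrictions:

1. the graph is one fixed periodic graph of degree at most 8, and only the couplings vary;
2. the degree is at most 8 and the couplings belong to $\{1,\dots,10^7\}$.

*Proof.* For item 1, fix a machine with an undecidable halting set and let $n$ vary. For item 2, take $n=0$ and let $M$ vary. ∎

**Remark.** The two restrictions cannot be combined, as only finitely many instances would remain. By padding each cell with isolated dimers, one can arrange its spins in a square. The corollary then concerns spins 1/2 on $\mathbb Z^2$ with periodic couplings of finite range. Stacking uncoupled copies extends it to all higher dimensions.

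### 6.2 The bulk gap

We now consider the infinite system. Following [17], the *bulk gap* $\Delta_{\rm bulk}$ is the supremum of the numbers $\gamma\ge0$ for which some state $\rho$ satisfies
$$\rho(X^*[H,X])\ge\gamma\bigl(\rho(X^*X)-|\rho(X)|^2\bigr) \tag{7}$$
for every local operator $X$. The states satisfying (7) with $\gamma=0$ are the *ground states*.

We use one known property of ground states [4]. Suppose that $\rho$ is a ground state and that a state $\rho'$ agrees with $\rho$ outside a finite region. Then the sum of the interaction terms meeting that region has expectation in $\rho$ at most its expectation in $\rho'$.

**Theorem 15.** For the antiferromagnets of Theorem 13, $\Delta_{\rm bulk}\ge1$ if $M$ does not halt on $n$, and $\Delta_{\rm bulk}=0$ otherwise.

*Proof.* Suppose $M$ does not halt on $n$, and let $\rho$ be the infinite product of the vacuum states of the cells. For a local $X$ and a large box around its support, the left side of (7) equals $\langle X\Omega_L,W\widetilde H_LX\Omega_L\rangle$. So (7) holds with $\gamma=1$ by Theorem 13.

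Suppose now that $M$ halts on $n$ and that some $\rho$ satisfies (7) with $\gamma>0$. Taking $X=N_c$ shows that each $N_c$ has a definite value in $\rho$. Let $A$ be the set of active blocks.

Call $c\in A$ *isolated* if it meets no other block of $A$. For such a block, let $\Pi$ project onto the values that $A$ prescribes for $c$ and for the blocks meeting it. Then $\rho(\Pi)=1$, and every operator $Y$ on the star of $c$ satisfies
$$[H,\Pi Y]=W\,\Pi\,[K_c,Y].$$
Apply (7) with $Y$ mapping an excited eigenvector of $K_c$ to a lowest one. This shows that, in $\rho$, the star is supported on the kernel of $G_c$.

If $|c|\ge3$, this kernel has total spin $j>0$ by Lemma 4. The three components of the total spin commute with $K_c$, and their variances sum to at least $j(j+1)-j^2>0$. This contradicts (7). So every isolated block is a link, and is in its singlet state.

Next, replace $\rho$ by $\Omega_L$ inside a box of side $L$. The property quoted above gives $\rho(\widetilde H_L)=O(L)$. By Theorem 9(1), only $O(L)$ monomers of the box fail to be covered exactly once by $A$. So there are arbitrarily large squares of cells in which every monomer is covered exactly once. Away from the border of such a square, all active blocks are isolated, and hence are links. By Lemma 8 they are the links of the vacuum. Thus $\rho$ coincides with the vacuum state on arbitrarily large squares.

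Choose $h$ with $W\varepsilon\lambda^h<\gamma$. Let $\Psi$ be the eigenvector given by Lemma 12 and Theorem 9(4), on a box placed strictly inside one of these vacuum squares and with a wide margin of vacuum cells. Take $X=|\Psi\rangle\langle\Omega_L|$ on this box. The terms of $H$ that cross its border involve inactive dimers, so they contribute nothing. Therefore
$$\rho(X^*[H,X])=W\varepsilon\lambda^h,\qquad\rho(X^*X)=1,\qquad\rho(X)=0,$$
which contradicts (7). ∎

**Remark.** Uniqueness of the ground state is claimed only on boxes and tori. The infinite system has other ground states, such as those given by defect-free configurations that fill the plane.

## 7 Perspectives

We have shown that antiferromagnetic exchange between spins 1/2 is enough to make the spectral gap undecidable. The interaction is natural, but the graphs are engineered and their cells are very large. In particular, the result says nothing about a specific lattice such as the kagome lattice. Several questions remain.

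**Couplings.** Is GAP undecidable when all couplings equal 1? Our dimers are switched off by an internal coupling that nearly cancels the energy of their star, so other gadgets seem necessary. Also, on our fixed graph, the guaranteed ratio of the gap to the largest coupling decays like $n^{-3}$. We do not know whether it can be kept constant, as it is for the general interactions of [7].

**Geometry.** Our gadgets use triangles and the second dimension. It would be interesting to treat bipartite graphs, where the ground state obeys the Marshall sign rule [11], and graphs that are periodic in only one direction. The question of [7] about fully translation-invariant models of small local dimension is not settled here.

**Perturbations.** The construction relies on an exact tie between the vacuum and the interior of a square. A small change of couplings can break this tie, and a similar fragility is studied for the one-dimensional model in [9]. We do not know whether undecidability can hold robustly within the class of Heisenberg antiferromagnets.
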